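\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Nn}{{\mathcal N}}
\newcommand{\Oo}{{\mathcal O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\wh}{\widehat}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\se}{\stackrel{s}{\hookrightarrow}}
\newcommand{\er}{\hfill$\Diamond$}

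\title[Four-dimensional obstructions in every dimension]
{Four-dimensional embedding obstructions persist for ellipsoids of every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The ECH capacities decide when one four-dimensional ellipsoid embeds symplectically into another. Many of these obstructions are lost when both ellipsoids are multiplied by $\C$. We show that every one of them nevertheless obstructs embeddings of ellipsoids in every higher dimension. If the optimal scaling factor for a four-dimensional pair is $\ga>1$, and $k$ equal short axes are added to both ellipsoids, then the new optimal factor is asymptotically at least $(k+1)\ga/(k\ga+1)$ and at most $\ga^{2/(k+2)}$. Hence the four-dimensional problem can be recovered from the problem in any higher dimension. In each dimension $2n\ge 6$ we also find the optimal ball for two open sets of ellipsoids; for example, the optimal ball for $E(1,5,5)$ has capacity $10/3$. It follows that volume, together with all obstructions that survive stabilization, does not solve the ellipsoid embedding problem in any of these dimensions. The proofs lift exceptional curves with arbitrarily many ends to rigid rational curves in toric blowups.
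\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

For $a=(a_1,\dots,a_n)\in\R^n_{>0}$, let
\[
E(a)=\Bigl\{\frac{\pi|z_1|^2}{a_1}+\dots+\frac{\pi|z_n|^2}{a_n}<1\Bigr\}\subset\C^n .
\]
We write $\mu^{\times n}$ for $n$ copies of $\mu$, and put $B^{2n}(\mu)=E(\mu^{\times n})$ and $\la E(a)=E(\la a)$. The notation $X\se Y$ means that $X$ embeds symplectically into $Y$. The {\em ellipsoid embedding problem} is to compute
\[
c\bigl(X,E(b)\bigr)=\inf\{\la\mid X\se \la E(b)\}
\]
when $X$ is an ellipsoid.

In dimension four the answer is known. List the numbers $ma_1+m'a_2$, with $m,m'\in\Z_{\ge0}$, in nondecreasing order and with repetitions, as $\Nn_0(a),\Nn_1(a),\dots$. These are Hutchings' embedded contact homology (ECH) capacities \cite{Hu}, and McDuff \cite{M2} proved that
\begin{equation}\label{eq:hofer}
E(a)\se E(b)\quad\Longleftrightarrow\quad \Nn_j(a)\le \Nn_j(b)\ \text{ for all } j.
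\end{equation}
The function $c_0(x)=c(E(1,x),B^4(1))$ was worked out by McDuff and Schlenk \cite{MS}. It is an infinite staircase for $x<\tau^4$, where $\tau=\frac{1+\sqrt5}2$, and it equals $\frac{1+x}3$ for $\tau^4\le x\le 7$.

In higher dimensions there is not even a conjectural answer, and most of what is known points toward flexibility. Guth's embeddings \cite{G} show that the direct analogue of \eqref{eq:hofer} is false. Buse and Hind \cite{BH1,BH2} showed that a sufficiently thin ellipsoid is obstructed only by volume. Siegel and Yao \cite{SY} conjectured that the four-dimensional obstructions to packing a ball by balls all disappear in higher dimensions, apart from volume and Gromov's two ball theorem, and the recent preprint \cite{OAI} proves this.

Rigidity in higher dimensions has mainly been studied through the {\em stabilized} problem, in which the domain and target are multiplied by $\C$. Hind's folding construction \cite{Hi} shows that
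\begin{equation}\label{eq:fold}
E(1,x,R)\se B^4(\mu)\times\C\quad\text{for all $R$ and all }\ \mu>\frac{3x}{x+1}.
\end{equation}
Building on \cite{HK,CGH}, Cristofaro-Gardiner, Hind and McDuff \cite{CGHM} proved that this is optimal along the ghost stairs, and McDuff and Siegel \cite{MSi2} later proved it optimal for every $x\ge\tau^4$. Thus for $x>\tau^4$ the four-dimensional answer does not survive stabilization. In particular the obstruction $\frac{1+x}{3}$, which is carried by a cubic curve with two ends, is lost; see \cite[\S3.2]{CGHM}.

To our knowledge, every obstruction found so far to embedding one ellipsoid of dimension at least six into another is either the volume or survives stabilization. The second kind includes the Ekeland--Hofer capacities \cite{EH} and the obstructions in \cite{S,MSi1,F}. One might therefore hope for a positive answer to the following.

\begin{question}\label{q:main}
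Let $E,E'$ be ellipsoids of dimension $2n\ge6$. Suppose that $\vol E<\vol E'$, and that every compact subset of $E\times\C$ embeds into $E'\times\C$. Must we have $c(E,E')\le1$?
\end{question}

We show that the answer is no. In fact the whole of the four-dimensional theory is present in each higher dimension.

\subsection{Short axes}

Fix $a,b\in\R^2_{>0}$ and $k\ge1$, and put
\[
\ga=c\bigl(E(a),E(b)\bigr)=\sup_{j\ge1}\frac{\Nn_j(a)}{\Nn_j(b)},\qquad
\ga_k(\de)=c\bigl(E(a,\de^{\times k}),E(b,\de^{\times k})\bigr).
\]
The stabilized problem concerns large $\de$. We consider small $\de$ instead. If $\ga\le1$, then $\ga_k(\de)=1$ for small $\de$, by nonsqueezing and the suspension construction of \cite{BH1}. Our main result treats the other case.

\begin{theorem}\label{thm:main}
If $\ga>1$, then for every $k\ge1$
\[
1<\frac{(k+1)\ga}{k\ga+1}\;\le\;\liminf_{\de\to0}\ga_k(\de)\;\le\;\limsup_{\de\to0}\ga_k(\de)\;\le\;\ga^{2/(k+2)}.
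\]
\end{theorem}

So any failure of an ECH inequality gives an obstruction in dimension $2k+4$, of a size that stays bounded below as $\de\to0$. This yields a converse to suspension.

\begin{corollary}\label{cor:converse}
For each $k\ge1$ the following are equivalent.
\begin{itemize}
\item[(i)] $\Nn_j(a)\le\Nn_j(b)$ for all $j$.
\item[(ii)] $E(a,\de^{\times k})\se E(b,\de^{\times k})$ for all $\de>0$.
\item[(iii)] $E(a,\de^{\times k})\se E(b,\de^{\times k})$ for a sequence $\de\to0$.
\end{itemize}
\end{corollary}

The lower bound has a geometric meaning. The symplectic reduction of $\la E(b,\de^{\times k})$ at the level where each short coordinate has $\pi|z_j|^2=\frac{\la\de}{k+1}$ is $\frac{\la}{k+1}E(b)$. The reduction of $E(a,\de^{\times k})$ at the same level is $(1-\frac{k\la}{k+1})E(a)$. The bound says that the second must embed into the first, even though the embeddings we consider are not assumed to be equivariant.

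The upper bound in Theorem~\ref{thm:main} is attained when $\ga$ is the volume ratio. The lower bound cannot be improved to first order in $\ga-1$; see Remark~\ref{rmk:sharp}. We do not determine the limit in general, and leave the following open.

\begin{question}
If $\ga>1$, does $\ga_k(\de)$ converge, as $\de\to0$, to the larger of $\frac{(k+1)\ga}{k\ga+1}$ and the volume bound $\bigl(\frac{a_1a_2}{b_1b_2}\bigr)^{1/(k+2)}$?
\end{question}

\subsection{Embeddings into a ball}

The new obstructions also occur when no axis is short, and then they give exact answers. First, the cubic curve that is lost under stabilization gives a sharp obstruction in every dimension.

\begin{theorem}\label{thm:C0}
Let $n\ge3$ and $\tau^4<x\le7$, and suppose that $\frac x3\le y_j\le\frac{1+x}3$ for $3\le j\le n$. Then
\[
c\bigl(E(1,x,y_3,\dots,y_n),B^{2n}(1)\bigr)=\frac{1+x}{3}.
\]
\end{theorem}

This answers Question~\ref{q:main}, even for domains of very small volume.

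\begin{corollary}\label{cor:answer}
Let $n\ge3$, $E=E\bigl(1,7,(\frac73)^{\times(n-2)}\bigr)$ and $\frac{21}8<\mu<\frac83$. Then
\[
\vol E<\tfrac{64}{63}\bigl(\tfrac89\bigr)^{n-2}\vol B^{2n}(\mu),
\]
and every compact subset of $E\times\C$ embeds into $B^{2n}(\mu)\times\C$. However, $E$ does not embed into $B^{2n}(\mu)$.
\end{corollary}

A second example comes from the cubic surface.

\begin{theorem}\label{thm:cubic}
Let $n\ge3$, $3\le x\le\frac{50}9$ and $x\le y\le 6$, and suppose that $\frac52\le y_j\le3$ for $4\le j\le n$. Then
\[
c\bigl(E(1,x,y,y_4,\dots,y_n),B^{2n}(1)\bigr)=\max\Bigl\{3,\ \tfrac23\min(x,5)\Bigr\}.
\]
\end{theorem}

Thus $c(E(1,5,5),B^6(1))=\frac{10}3$, whereas the Ekeland--Hofer capacities give only $3$ and the volume gives only $25^{1/3}<3$.

\subsection{Methods and relationship with the stabilized problem}

Following McDuff and Polterovich \cite{MP}, we blow up the embedded domain and obtain obstructions from closed rational curves. A four-dimensional obstruction is carried by a $(-1)$-curve in a blowup of a rational surface. Suppose that this surface is cut out by $k$ hypersurfaces in a manifold of complex dimension $k+2$. The curve remains rigid and regular if, after blowing up, each of the $k$ new normal directions has degree $-1$ along it.

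In the stabilized problem the new normal directions start out trivial, and each end of the curve lowers their degree by one. This is why the curves used in \cite{HK,CGH,CGHM,MSi1} have one end. When the new axes are finite, the normal directions start with positive degree, and the loss at each end depends on the ratios of the axes. A curve with any number of ends can then arrive at degree $-1$.

For Theorem~\ref{thm:main} we compactify the target to a $\C P^k$-bundle over a rational surface. Placing the curve in the zero section gives an obstruction only when the short axes of the domain and target have ratio $1+O(\de)$. To obtain a definite scaling factor, we place it instead in the graph of a generic meromorphic section whose polar divisor has degree of order $1/\de$. The main point is that no other stable map then represents the same class.

The closest earlier result is the theorem of Siegel and Yao \cite{SY} that the ECH capacities govern embeddings $E(a)\times\Sigma\se E(b)\times\Sigma$, where $\Sigma$ is a closed surface. Their proof also lifts exceptional curves. It uses the closed surface inside the domain to deform the blowup to a product, and an ellipsoid contains no such surface. The expression $2\ga/(\ga+1)$ also has a precursor. It is the limit, as $p,q\to\infty$ with $p/q\to\ga$, of the sharp value $2p/(p+q-1)$ found in \cite{CGHS} for stabilized embeddings of $E(1,p)$ into multiples of $E(1,q)$, where $p>q$ are integers of opposite parity.

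The tools are collected in \S\ref{sec:prelim}. Theorem~\ref{thm:main} is proved in \S\ref{sec:lift}, and the results about the ball are proved in \S\ref{sec:ball}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Suspension}

The first lemma is due to Buse and Hind \cite[Prop.~2.1]{BH1}. We include a proof because we need it for disconnected domains.

\begin{lemma}\label{lem:susp}
If $\bigsqcup_i E(a^i)\se E(b)$, then $\bigsqcup_i E(a^i,y)\se E(b,y)$ for all $y>0$.
\end{lemma}

\begin{proof}
Let $\phi$ be the given embedding. For $0<t\le1$, the map $\phi_t(x)=\sqrt t\,\phi(x/\sqrt t)$ embeds $\bigsqcup_i tE(a^i)$ into $tE(b)$. Since each $tE(a^i)$ is star-shaped, the map $(x,t)\mapsto\phi_t(x)$ pulls the standard form $\omega_0$ back to $\omega_0+dg\wedge dt$ for a smooth function $g(x,t)$. Let $z$ be the new coordinate and put $t=1-\pi|z|^2/y$, so that the area form in $z$ is $-\frac{y}{2\pi}\,dt\wedge d\arg z$. Then
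\[
(x,z)\mapsto\bigl(\phi_t(x),\,e^{-2\pi i g(x,t)/y}z\bigr)
\]
is injective. It is symplectic, because the rotation of $z$ contributes $dt\wedge dg$.
\end{proof}

The next lemma will give the upper bound in Theorem~\ref{thm:main}. Similar estimates appear in \cite[\S2]{BH2}.

\begin{lemma}\label{lem:thin}
Let $\rho\ge1$ and $A,\eps>0$. Then $E(\de,A)\se(1+\eps)E(\rho\de,A/\rho)$ for all sufficiently small $\de$.
\end{lemma}

\begin{proof}
By scaling we may take $A=1$. Let $R_a(t)$ be the number of $j$ with $\Nn_j(a)\le t$. By \eqref{eq:hofer}, we must show that
\[
R_{(\de,1)}\bigl((1+\eps)t\bigr)\ge R_{(\rho\de,1/\rho)}(t)\qquad\text{for all } t\ge0.
\]
This is clear for $t<1/\rho$, where the right side is $\lfloor t/\rho\de\rfloor+1$. In general put $f(t)=\sum_{m\ge0}\max(t-m,0)$. Counting lattice points row by row gives
\[
R_{(\de,1)}\bigl((1+\eps)t\bigr)\ge\frac{f(t)+\eps t}{\de},\qquad
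R_{(\rho\de,1/\rho)}(t)\le\frac{f(\rho t)}{\rho^2\de}+\rho t+1 .
\]
On $(j,j+1)$ we have $2f-tf'=(j+1)(t-j)\ge0$. Hence $f(t)/t^2$ is nonincreasing, and $f(\rho t)/\rho^2\le f(t)$. It remains to note that $\eps t/\de\ge\rho t+1$ when $t\ge1/\rho$ and $\de\le\eps/(2\rho)$.
\end{proof}

\subsection{Weight sequences and exceptional classes}\label{ss:weights}

The {\bf weight sequence} $w(a)=(w_1,\dots,w_r)$ of a rational pair $a$ is defined by the Euclidean algorithm. It is symmetric in $a_1,a_2$, it is empty if $a_1=0$, and for $0<a_1\le a_2$ it consists of $a_1$ followed by $w(a_1,a_2-a_1)$. The ellipsoid $E(a)$ contains disjoint balls of any sizes smaller than $w_1,\dots,w_r$; see \cite{M1}.

Now let $b_1\le b_2$ be positive rational numbers, and write $w(b_2-b_1,b_2)=(u_1,\dots,u_l)$. The moment triangle $\Delta_b$ of $E(b)$ is obtained from that of $B^4(b_2)$ by successively cutting off corners of sizes $u_1,\dots,u_l$, none of them at the origin \cite{M1,CG}. These cuts define an $l$-fold toric blowup $M_0$ of $\C P^2$. Denote the line class by $L$ and the exceptional classes by $F_j$. Then
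\[
\beta=b_2L-\sum u_jF_j
\]
is a nef class on $M_0$, with polygon $\Delta_b$ and $\beta^2=b_1b_2$.

Let $M$ be the blowup of $\C P^2$ at $l$ very general points. Both $M_0$ and $M$ are fibers of the family of all $l$-fold iterated blowups of $\C P^2$. This is a smooth projective family over an irreducible base, and we use it to identify their cohomology. A class that is ample on $M_0$ is ample on a Zariski open set of fibers, and so is ample on $M$.

Let $\wh M$ be the blowup of $M$ at $r$ further very general points $p_1,\dots,p_r$, with exceptional classes $e_1,\dots,e_r$. An {\bf exceptional class} is the class of a $(-1)$-curve in $\wh M$. We write it as $A-\sum m_ie_i$ with $A\in H^2(M;\Z)$. By Nagata's work \cite{N}, these are exactly the classes obtained from $e_1$ by Cremona moves, and hence are the classes that govern the symplectic packing problem; see \cite[\S1.2]{MS}.

Given any $w\in\R^r_{>0}$, let $\ga(w,b)$ be the least $t>0$ for which $t\beta-\sum w_ie_i$ has nonnegative square and is nonnegative on every exceptional class. The packing criterion in \cite[\S1.2]{MS}, combined with McDuff's reduction of ellipsoid embeddings to ball packings (\cite{M1,M2}, see also \cite[Thm.~2.1]{CG}), gives the following.

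\begin{proposition}\label{prop:4d}
If $a$ and $b$ are rational, then $c(E(a),E(b))=\ga(w(a),b)$.
\end{proposition}

We also use de Fernex's result \cite[Prop.~2.4]{dF} that, on a blowup of $\C P^2$ at very general points, every irreducible rational curve of negative square is a $(-1)$-curve. It allows us to isolate a single obstructing curve.

\begin{lemma}\label{lem:isolate}
Suppose that $\sqrt{\sum w_i^2/(b_1b_2)}<t<\ga(w,b)$. Then there are a class $\beta'\in H^2(M;\R)$ with $\beta'-\beta$ ample on $M_0$, numbers $0<w_i'<w_i$ and $\ga'>t$, and a $(-1)$-curve $C\subset\wh M$ with the following properties. The curve $C$ is not one of the $e_i$, and the class
\[
P=\ga'\beta'-\sum w_i'e_i
\]
has $P\cdot C=0$ and $P\cdot\Gamma>0$ for every other irreducible rational curve $\Gamma\subset\wh M$.
\end{lemma}

\begin{proof}
The class $t\beta-\sum w_ie_i$ has positive square and is negative on some exceptional class. Choose $\beta'$ and $w'$ as in the statement, so close to $\beta$ and $w$ that $Q=t\beta'-\sum w'_ie_i$ has the same two properties. We can arrange that the $w_i'$ and the coefficients of $\beta'$ are algebraically independent over $\Q$. Note that $\beta'$ is ample on $M_0$, and hence on $M$.

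Only finitely many exceptional classes are nonpositive on $Q$. Indeed, such a class is nonnegative on $L$, and so is orthogonal to some point of the segment from $Q$ to $L$. This segment is a compact subset of the open positive cone. Hence the intersection form is uniformly negative definite on the orthogonal complements of its points, and the classes in question form a bounded set.

None of these classes $A-\sum m_ie_i$ is an $e_i$, so each has $\beta'\cdot A>0$. Let $\ga'>t$ be the largest of the ratios $\sum m_iw_i'/(\beta'\cdot A)$. By algebraic independence, two of these classes with the same ratio are proportional, and hence equal. So the maximum is attained by a single class $C$. Then $P\cdot C=0$, and $P$ is positive on every other exceptional class.

Any other irreducible rational curve has nonnegative square, by de Fernex's result. Since $P^2>0$ and $P\cdot L>0$, the Hodge index theorem shows that $P$ is positive on it.
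\end{proof}

\subsection{Toric blowups and rigid curves}\label{ss:toric}

Let $W$ be a smooth projective variety of complex dimension $n$, and let $p\in W$ be a point with local holomorphic coordinates $z_1,\dots,z_n$. Let $a\in\R^n_{>0}$ be a multiple of an integer vector, and put
\[
h_a(v)=\min_j a_jv_j .
\]
The {\bf weighted multiplicity} of a curve $\Gamma$ at $p$ is
\[
\mult_a\Gamma=\sum_{\text{branches of $\Gamma$ at $p$}}h_a(\ord z_1,\dots,\ord z_n),
\]
where some of the orders may be infinite.

Write $\mathbf e_1,\dots,\mathbf e_n$ for the standard basis of $\R^n$. The domains of linearity of $h_a$ in the positive orthant form a fan $\Sigma_a$, namely the star subdivision of the orthant at $(1/a_1,\dots,1/a_n)$. We call a fan {\bf admissible} for $a$ if it is smooth and is obtained from $\Sigma_a$ by star subdivisions at interior vectors of the orthant. Such fans exist, since any fan can be made smooth by star subdivisions that leave its smooth cones intact \cite[Thm.~11.1.9]{CLS}.

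An admissible fan defines a projective blowup of $W$ that is an isomorphism away from $p$. It has an exceptional divisor $E_v$ for the primitive generator $v$ of each interior ray. Put $E_a=\sum h_a(v)E_v$. For suitable $m$, the divisor $mE_a$ is cut out by the pullback of the ideal $(z_1^{ma_1},\dots,z_n^{ma_n})$. Therefore
\begin{equation}\label{eq:Ea}
E_a\cdot\wh\Gamma=\mult_a\Gamma,\qquad E_a\cdot\Gamma'\le0,
\end{equation}
where $\wh\Gamma$ is the strict transform of a curve $\Gamma\subset W$ and $\Gamma'$ is any curve contracted by the blowup.

We now do this at distinct points $p_1,\dots,p_r$ with vectors $a^1,\dots,a^r$, and call the result $\Pi:\wh W\to W$. We abbreviate $\sum_i\mult_{a^i}\Gamma$ to $\mult\Gamma$. The next lemma is the toric version of the standard relation between balls and blowups in \cite{MP}.

\begin{lemma}\label{lem:blowup}
Let $\Omega$ be a K\"ahler form on $W$, and suppose that $\bigsqcup_i E(a^i)\se(W,\Omega)$. Then $\Pi^*[\Omega]-\sum_i E_{a^i}$ is a limit of classes of symplectic forms on $\wh W$ that are joined to a K\"ahler form by paths of symplectic forms.
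\end{lemma}

\begin{proof}
We describe the construction at one point. Since the blowup is projective, its fan carries a strictly concave piecewise linear function $h_0$ that vanishes on the boundary of the orthant. For small $\eps$ the function $h=(1-\eps)h_a+\eps^2h_0$ has the same properties, and $h(v)<h_a(v)$ on the interior rays. Hence
\[
\Delta_h=\{x\in\R^n_{\ge0}\mid\langle v,x\rangle\ge h(v)\text{ for all interior rays }v\}
\]
is a Delzant polyhedron with the given fan. It agrees with the orthant outside a compact subset of the moment simplex $\{\sum x_j/a_j<1\}$ of $E(a)$. So we may replace the image of $E(a)$ by the corresponding part of the symplectic toric manifold with polyhedron $\Delta_h$. Call the result $W_h$.

This manifold varies in a smooth family when $h$ and $E(a)$ are scaled by $s\in(0,1]$, and when the embedding is moved by an isotopy. After changing $\Omega$ within its K\"ahler class, which is harmless by Moser's theorem, we may assume that it is standard near $p$ in a multiple of the given coordinates. Any two embeddings become isotopic when restricted to sufficiently small ellipsoids. So for small $s$ we may take the embedding to be the coordinate chart.

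Let $\vartheta$ be a torus invariant curvature form for the relatively ample class $-\sum h(v)E_v$, supported near the exceptional set. For small $s$ the form $\Pi^*\Omega+s\vartheta$ is K\"ahler, and its moment image over the chart is given by $\Delta_{sh}$. By Delzant's theorem, $W_{sh}$ is therefore $\wh W$ with this form. Following the family back to $s=1$ gives a form in the class $\Pi^*[\Omega]-\sum h(v)E_v$. Now let $\eps\to0$.
\end{proof}

We will use genus zero Gromov--Witten invariants of closed symplectic manifolds \cite{FO,LT}, through three standard properties. They are unchanged by deformations of the symplectic form. They vanish on nonzero classes of nonpositive area. Finally, if for a compatible complex structure the only stable map in a class is an embedded sphere with normal bundle $\Oo(-1)^{\oplus(n-1)}$, then the invariant of that class is $1$. When $n=3$ the manifold is semipositive, and no virtual techniques are needed.

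\begin{proposition}\label{prop:obs}
Let $C\subset W$ be an irreducible rational curve satisfying the following conditions.
\begin{itemize}
\item[(a)] Its strict transform $\wh C\subset\wh W$ is smooth, with normal bundle $\Oo(-1)^{\oplus(n-1)}$.
\item[(b)] There is a class $\eta\in H^2(W;\R)$ with $\eta\cdot C<\mult C$, and with $\eta\cdot\Gamma\ge\mult\Gamma$ for every irreducible rational curve $\Gamma\ne C$ such that $[C]-[\Gamma]$ is effective or zero.
\end{itemize}
If $\Omega$ is a K\"ahler form on $W$ and $\bigsqcup_iE(a^i)\se(W,\Omega)$, then $[\Omega]\cdot C\ge\mult C$.
\end{proposition}

\begin{proof}
Put $\Theta=\Pi^*\eta-\sum E_{a^i}$, and consider a genus zero stable map in the class $[\wh C]$. The image of each nonconstant component is either contracted by $\Pi$, or is $\wh C$, or is the strict transform of a curve $\Gamma$ as in (b). By \eqref{eq:Ea} and (b), $\Theta$ is nonnegative on curves of the first and third kinds, while $\Theta\cdot\wh C<0$. So some component covers $\wh C$.

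What is left after removing one copy of $\wh C$ is an effective cycle homologous to zero, and is therefore empty. Thus the stable map is the inclusion of $\wh C$, and by (a) the invariant of $[\wh C]$ is $1$. Hence every form provided by Lemma~\ref{lem:blowup} is positive on $[\wh C]$. In the limit this is the stated inequality.
\end{proof}

Condition (a) will always be checked in the following situation. Let $n=k+2$, and let $H_1,\dots,H_k\subset W$ be hypersurfaces that contain $C$ and the $p_i$, and are smooth and transverse there. Denote their intersection by $S$. At each $p_i$ we use coordinates $(x_1,x_2,y_1,\dots,y_k)$ in which $y_j$ is an equation for $H_j$.

Near the exceptional set, the strict transform $\wh H_j$ is the toric divisor of the ray $\mathbf e_{j+2}$. So the $\wh H_j$ are smooth and transverse along $\wh C$, and
\begin{equation}\label{eq:Hhat}
\wh H_j=\Pi^*H_j-\sum_v v_{j+2}E_v .
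\end{equation}
Their intersection $\wh S$ is a toric blowup of $S$. Its exceptional curves are the $E_v\cap\wh S$ for those $v$ that span a cone of the fan together with
\[
\Lambda=\langle\mathbf e_3,\dots,\mathbf e_n\rangle,
\]
and the corresponding rays for $\wh S$ are spanned by $(v_1,v_2)$.

\begin{lemma}\label{lem:normal}
\begin{itemize}
\item[(i)] If $\wh C$ is a $(-1)$-curve in $\wh S$ and $\wh H_j\cdot\wh C=-1$ for all $j$, then condition {\rm(a)} holds.
\item[(ii)] Suppose that $a=(w,w,w/\nu_1,\dots,w/\nu_k)$ with $\nu_j\in\Z_{>0}$. Then there is an admissible fan for which $\wh S$ is the ordinary blowup of $S$ at $p$. For a curve $\Gamma\subset S$ of multiplicity $m$ at $p$ we have $\mult_a\Gamma=wm$, and the point $p$ contributes $-\nu_jm$ to $\wh H_j\cdot\wh\Gamma$.
\end{itemize}
\end{lemma}

\begin{proof}
In (i), the normal bundle of $\wh C$ is an extension of $\Oo(-1)^{\oplus k}$ by $\Oo(-1)$. It splits because $H^1(\C P^1,\Oo)=0$.

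In (ii), the interior ray of $\Sigma_a$ is $v=(1,1,\nu_1,\dots,\nu_k)$. The two maximal cones that contain $\Lambda$ are $\langle v,\mathbf e_1,\Lambda\rangle$ and $\langle v,\mathbf e_2,\Lambda\rangle$. Both are smooth, so we may resolve without subdividing them. The claims now follow from \eqref{eq:Hhat} and the definition of $\mult_a$.
\end{proof}

\section{Lifting the exceptional curves}\label{sec:lift}

\subsection{The setup}\label{ss:setup}

The lower bound in Theorem~\ref{thm:main} is a consequence of the following packing statement.

\begin{proposition}\label{prop:pack}
Let $w\in\R^r_{>0}$, let $b$ be rational, and suppose that $\ga=\ga(w,b)>1$. Then for every $k\ge1$
\[
\liminf_{\de\to0}\ c\Bigl(\bigsqcup_iE(w_i,w_i,\de^{\times k}),\,E(b,\de^{\times k})\Bigr)\ \ge\ \frac{(k+1)\ga}{k\ga+1}.
\]
\end{proposition}

Taking $b=(1,1)$, we see that every four-dimensional ball packing obstruction reappears for packings by ellipsoids in higher dimensions. This should be compared with the flexibility of packings by round balls in \cite{OAI}.

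\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Proposition~\ref{prop:pack}]
For the lower bound we may assume that $a$ and $b$ are rational. Indeed, slightly shrinking $a$ and enlarging $b$ cannot increase $\ga_k(\de)$, and changes $\ga$ only slightly. Let $w=w(a)$ and $s<1$. By Lemma~\ref{lem:susp},
\[
\bigsqcup_iE(sw_i,sw_i,\de^{\times k})\se E(a,\de^{\times k}).
\]
By Proposition~\ref{prop:4d} we have $\ga(sw,b)=s\ga$. Now apply Proposition~\ref{prop:pack} and let $s\to1$.

For the upper bound put $\la=\ga^{2/(k+2)}$. Apply Lemma~\ref{lem:thin}, with $\rho=\sqrt\la$, to each of the $2k$ pairs formed by a short axis and one of the first two axes, using Lemma~\ref{lem:susp} to carry the other axes along. For any $\eps>0$ and all small $\de$, this gives
\[
E(a,\de^{\times k})\se(1+\eps)\,E\bigl(\la^{-k/2}a,(\la\de)^{\times k}\bigr).
\]
Since $\la^{-k/2}\ga=\la$, we have $\la^{-k/2}E(a)\se\la E(b)$. Suspending this embedding completes the proof.
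\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:converse}]
That (i) implies (ii) follows from \eqref{eq:hofer} and Lemma~\ref{lem:susp}, and (ii) clearly implies (iii). If (i) fails then $\ga>1$, and Theorem~\ref{thm:main} shows that (iii) fails.
\end{proof}

\begin{remark}\label{rmk:sharp}
Let $a=(\ga,a_2)$ and $b=(1,b_2)$, where $1<\ga\le a_2\le b_2$. Then $c(E(a),E(b))=\ga$ by nonsqueezing and inclusion. If in the argument above we use all $k$ short axes to shrink $a_1$, we find that $\limsup\ga_k(\de)\le\ga^{1/(k+1)}$. This and the lower bound in Theorem~\ref{thm:main} are both $1+\frac{\ga-1}{k+1}+O((\ga-1)^2)$.\er
\end{remark}

The rest of this section proves Proposition~\ref{prop:pack}. Suppose first that $\ga^2=\sum w_i^2/(b_1b_2)$. Then volume gives the lower bound $\ga^{2/(k+2)}$ for every $\de$. This suffices, because the arithmetic-geometric mean inequality gives
\[
\frac{(k+1)\ga}{k\ga+1}\le\ga^{1/(k+1)}\le\ga^{2/(k+2)}.
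\]
Otherwise, choose $t>1$ as in Lemma~\ref{lem:isolate}, and let $\beta',w',\ga',P$ and
\[
C=A-\sum m_ie_i
\]
be the data given by that lemma. Denote the image of $C$ in $M$ by $\overline C$. All of these are now fixed, independently of $\de$. Since $t$ can be taken arbitrarily close to $\ga$ and $\ga'>t$, it is enough to prove the lower bound with $\ga'$ in place of $\ga$.

Put $\theta=\frac{\ga'-1}{k+1}>0$. For each small $\de$, choose $N,D\in H^2(M;\Z)$ and integers $\ka_i$ with
\begin{equation}\label{eq:round}
\de N=\beta'+O(\de),\qquad\de D=\theta\beta'+O(\de),\qquad\de\ka_i=w_i'+O(\de).
\end{equation}
Then the class
\[
G=N+(k+1)D-\sum\ka_ie_i
\]
satisfies $\de G=P+O(\de)$, so $G\cdot C$ is bounded. Add $(G\cdot C+1)C$ to $G$, absorbing the change into $N$ and the $\ka_i$. This preserves \eqref{eq:round}, and arranges that
\begin{equation}\label{eq:G}
G\cdot C=-1 .
\end{equation}
For small $\de$ we have $0<\de\ka_i<w_i$, and $\de N-\beta$ is ample on $M_0$. In particular $N$ is ample on $M_0$ and on $M$.

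\subsection{The bundle and the surface}

We use the same letter for a class on $M$, the line bundle it determines, and their pullbacks. Let $W\to M$ be the bundle of lines in $\Oo\oplus N^{\oplus k}$, with homogeneous fiber coordinates $[z_0:\dots:z_k]$. Let $\xi$ be the class of the divisor $\{z_1=0\}$. Thus $z_1,\dots,z_k$ are sections of $\xi$, and $z_0$ is a section of $\xi-N$. Since $\xi$ is nef and relatively ample and $N$ is ample on $M$, every positive combination of $\xi$ and $N$ is a K\"ahler class.

\begin{lemma}\label{lem:target}
For all $\la,\eps>0$, the ellipsoid $\la E(b,\de^{\times k})$ embeds into $(W,\Omega)$, where $\Omega$ is a K\"ahler form in the class $\la\de\,\xi+\eps N$.
\end{lemma}

\begin{proof}
Let $W_0$ be the corresponding bundle over $M_0$. It is toric. Let $\Delta_N$ be the polygon of $N$, placed with its standard corner at the origin. The moment polytope of the given class on $W_0$ is
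\[
\Bigl\{(x,s)\in\R^2\times\R^k_{\ge0}\ \Big|\ \sum s_j\le\la\de,\ \ x\in\bigl(\la\de+\eps-\sum s_j\bigr)\Delta_N\Bigr\}.
\]
Since $\de N-\beta$ is ample, $\Delta_b\subset\de\Delta_N$. So this polytope contains the moment simplex of $\la E(b,\de^{\times k})$, with the same corner at the origin, and the ellipsoid embeds into $W_0$.

Now $W_0$ and $W$ are fibers of a smooth projective family. The class is K\"ahler over the Zariski open subset of the base where $N$ is ample, and this subset is connected. By Moser's theorem the two fibers are symplectomorphic.
\end{proof}

Call an irreducible curve $\Gamma\subset M$ {\bf short} if $\beta'\cdot\Gamma\le\beta'\cdot A$. Because $\beta'$ is ample, the short curves lie in finitely many linear systems. Choose $J$, independent of $\de$, that bounds the dimensions of these systems and the multiplicity of a short curve at any point.

\begin{lemma}\label{lem:sections}
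For small $\de$ there are sections $t_1,\dots,t_k$ of $D$ and $s_1,\dots,s_k$ of $N+D$ with the following properties.
\begin{itemize}
\item[(i)] Their zero sets are smooth curves that meet transversally, have no triple points, and miss the $p_i$.
\item[(ii)] The finite set $Z$ of points where two of the sections vanish is disjoint from $\overline C$.
\item[(iii)] Every short curve contains at most $\binom{2k}2J$ points of $Z$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $H$ be a very ample class on $M$. The sum of $K_M+4H$ and any nef class is very ample; see \cite[\S1.8]{La}. By \eqref{eq:round}, both $D-JH$ and $N+D-JH$ are therefore very ample for small $\de$. So $D$ and $N+D$ are very ample, and any $J+1$ distinct points impose independent conditions on their sections. Properties (i) and (ii) now hold for general sections, by Bertini's theorem.

For (iii), consider the tuples formed by a short curve and $J+1$ distinct points on it. They form a family of dimension at most $2J+1$. For a given tuple, requiring two of our sections to vanish at all $J+1$ points imposes $2J+2$ independent conditions. Hence a general pair of sections has at most $J$ common zeros on each short curve. There are $\binom{2k}2$ pairs.
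\end{proof}

Define hypersurfaces in $W$, all in the class $\xi+D$, by
\[
H_j=\{t_jz_j=s_jz_0\},\qquad 1\le j\le k.
\]
At a point of $M\smallsetminus Z$ at most one of the $2k$ sections vanishes, so the $k$ linear forms $t_jz_j-s_jz_0$ are independent there. Hence over $M\smallsetminus Z$ the $H_j$ are smooth and transverse, and their intersection $S$ is the image of the section
\begin{equation}\label{eq:sigma}
\sigma=\Bigl[\ \prod_it_i\ :\ s_1\prod_{i\ne1}t_i\ :\ \dots\ :\ s_k\prod_{i\ne k}t_i\ \Bigr].
\end{equation}
For an irreducible curve $\Gamma\subset M$, write $\sigma(\Gamma)$ for the closure of its lift.

\begin{lemma}\label{lem:degree}
There is a constant $K$, independent of $\de$, such that every short curve $\Gamma$ satisfies
\[
\xi\cdot\sigma(\Gamma)\ge(N+kD)\cdot\Gamma-K .
\]
Moreover $\xi\cdot\sigma(\overline C)=(N+kD)\cdot A$.
\end{lemma}

\begin{proof}
The entries of \eqref{eq:sigma} are sections of $kD$ and of $N+kD$. So $\xi\cdot\sigma(\Gamma)$ equals $(N+kD)\cdot\Gamma$ minus the degree of their common zero divisor on the normalization of $\Gamma$. This divisor lies over $Z$, which proves the second claim.

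At a point $q\in Z$ exactly two of the sections vanish, and they do so transversally. If they are $t_i,t_j$ or $t_j,s_j$, then each of them is, up to a unit, an entry of \eqref{eq:sigma}. In the other cases some entry is a unit. Either way, the ideal generated by the entries contains the maximal ideal of $q$. Hence the part of the common zero divisor over $q$ has degree at most the multiplicity of $\Gamma$ at $q$. By Lemma~\ref{lem:sections}(iii) we may take $K=\binom{2k}2J^2$.
\end{proof}

\subsection{The rest of the proof}

We apply Proposition~\ref{prop:obs} to the curve $\sigma(\overline C)$, the points $\sigma(p_i)$ and the vectors
\[
a^i=(\de\ka_i,\de\ka_i,\de^{\times k}).
\]
At each point we use coordinates $x_1,x_2$ pulled back from $M$, together with local equations $y_j$ for the $H_j$. We take the fans given by Lemma~\ref{lem:normal}(ii), with $\nu_1=\dots=\nu_k=\ka_i$.

\medskip\noindent
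{\bf Step 1.} {\it Condition {\rm(a)} holds.}

Since $\overline C$ misses $Z$, the strict transform of $\sigma(\overline C)$ has a neighborhood in $\wh S$ that is isomorphic to a neighborhood of $C$ in $\wh M$. So it is a $(-1)$-curve. By Lemmas~\ref{lem:normal}(ii) and~\ref{lem:degree}, its intersection with each $\wh H_j$ is
\[
(N+kD)\cdot A+D\cdot A-\sum\ka_im_i=G\cdot C=-1 .
\]
Now use Lemma~\ref{lem:normal}(i).

\medskip\noindent
{\bf Step 2.} {\it Condition {\rm(b)} holds for small $\de$, with $\eta=\de(\xi+D)$.}

The calculation in Step 1 shows that
\[
\eta\cdot\sigma(\overline C)-\mult\sigma(\overline C)=-\de<0 .
\]
Let $\Gamma'\ne\sigma(\overline C)$ be an irreducible rational curve such that $[\sigma(\overline C)]-[\Gamma']$ is effective or zero. There are three cases.

Suppose first that $\Gamma'$ is not contained in some $H_j$. A branch of $\Gamma'$ at $\sigma(p_i)$ contributes at most $\de\ord y_j$ to $\mult\Gamma'$. Hence $\mult\Gamma'\le\de H_j\cdot\Gamma'=\eta\cdot\Gamma'$.

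Suppose next that $\Gamma'$ lies in every $H_j$ and in a fiber of $W$. Then it lies over a point of $Z$, so $\mult\Gamma'=0<\eta\cdot\Gamma'$.

In the remaining case $\Gamma'=\sigma(\Gamma)$ for an irreducible rational curve $\Gamma\ne\overline C$ in $M$. This curve is short, because the pullback of $\beta'$ to $W$ is nef. Let $\wh\Gamma$ be its strict transform in $\wh M$. By Lemmas~\ref{lem:normal}(ii) and~\ref{lem:degree},
\[
\eta\cdot\Gamma'-\mult\Gamma'\ \ge\ \de\,(G\cdot\wh\Gamma-K)\ =\ P\cdot\wh\Gamma+O(\de).
\]
The classes $[\wh\Gamma]$ of strict transforms of short rational curves other than $\overline C$ form a finite set that does not depend on $\de$. By Lemma~\ref{lem:isolate}, $P$ is positive on each of them. So the right side is positive for all such $\Gamma$ once $\de$ is small.

\medskip\noindent
{\bf Step 3.} {\it Completion of the proof.}

Let $\de$ be small enough for the steps above, and suppose that
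\[
\bigsqcup_iE(w_i,w_i,\de^{\times k})\se\la E(b,\de^{\times k}).
\]
Since $\de\ka_i<w_i$, Lemma~\ref{lem:target} gives an embedding of $\bigsqcup_iE(a^i)$ into $(W,\Omega)$. Apply Proposition~\ref{prop:obs} and let $\eps\to0$. Using \eqref{eq:G}, we obtain
\[
\la\de\,(N+kD)\cdot A\ \ge\ \de\sum\ka_im_i\ >\ \de\,\bigl(N+(k+1)D\bigr)\cdot A .
\]
By \eqref{eq:round}, this gives
\[
\la\ \ge\ \frac{1+(k+1)\theta}{1+k\theta}+O(\de)\ =\ \frac{(k+1)\ga'}{k\ga'+1}+O(\de).
\]
This proves Proposition~\ref{prop:pack}, and hence Theorem~\ref{thm:main}.\qed

\section{The case when the target is a ball}\label{sec:ball}

In this section $W=\C P^n$, where $n=k+2$, and $H$ is the hyperplane class. The ball $B^{2n}(\mu)$ embeds into $W$ with the Fubini--Study form in the class $\mu H$. We blow up a single point $p$.

\subsection{The plane cubic with two ends}

\begin{proof}[Proof of Theorem~\ref{thm:C0}]
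By \cite{MS}, we have $E(1,x)\se B^4(\frac{1+x}3)$. Since $y_j\le\frac{1+x}3$, Lemma~\ref{lem:susp} gives the upper bound. For the lower bound it suffices, by monotonicity, to consider
\[
a=\bigl(1,x,(\tfrac x3)^{\times k}\bigr),\qquad x\in\Q,\quad\tau^4<x\le7 .
\]

Let $H_1,\dots,H_k$ be hyperplanes meeting in a plane $S$, and let $C\subset S$ be an irreducible cubic with a node at $p$. All nodes are analytically equivalent, so we can choose local coordinates on $S$ in which $C$ has the equation
\[
(x_1-x_2^7)(x_1-x_2)=0 .
\]
Extend them to coordinates on $W$ as in \S\ref{ss:toric}. The two branches have orders $(7,1)$ and $(1,1)$ in $(x_1,x_2)$, so $\mult_aC=x+1$.

\medskip\noindent
{\bf Step 1.} {\it Condition {\rm(a)}.}

The interior ray of $\Sigma_a$ is spanned by $v_0=(x,1,3^{\times k})$. The vector $v=(7,1,3^{\times k})$ lies in $\langle v_0,\mathbf e_1\rangle$, while $v'=(1,\dots,1)$ lies in $\langle v_0,\mathbf e_2,\Lambda\rangle$. So the fan obtained by star subdivision at $v$ and $v'$ contains the smooth cones $\langle v,\Lambda\rangle$ and $\langle v',\Lambda\rangle$. Choose an admissible fan that still contains them.

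The two branches of $\wh C$ then meet the exceptional curves $E_v\cap\wh S$ and $E_{v'}\cap\wh S$ transversally, at points of their open orbits. Hence $\wh C$ is a smooth rational curve. The divisor with ray $(v_1,v_2)$ has discrepancy $v_1+v_2-1$, so
\[
-K_{\wh S}\cdot\wh C=9-7-1=1,
\]
and $\wh C$ is a $(-1)$-curve by adjunction. By \eqref{eq:Hhat}, $\wh H_j\cdot\wh C=3-3-1=-1$. Thus Lemma~\ref{lem:normal}(i) applies.

\medskip\noindent
{\bf Step 2.} {\it Condition {\rm(b)}.}

Take $\eta=\frac{3x}{x+1}H$. The inequality $\eta\cdot C<x+1$ says that $x^2-7x+1>0$, which holds because $x>\tau^4$. If $\Gamma$ is not contained in some $H_j$, then
\[
\mult_a\Gamma\le\tfrac x3\deg\Gamma\le\eta\cdot\Gamma ,
\]
since $x\le8$. Now let $\Gamma\ne C$ be an irreducible curve in $S$. On a branch of $\Gamma$ at $p$ with orders $(\alpha_1,\alpha_2)$, the equation of $C$ vanishes to order at least
\[
\min(\alpha_1,7\alpha_2)+\min(\alpha_1,\alpha_2)\ \ge\ \bigl(1+\tfrac1x\bigr)\min(\alpha_1,x\alpha_2).
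\]
By B\'ezout's theorem, $(1+\frac1x)\mult_a\Gamma\le3\deg\Gamma$. This is the required inequality.

\medskip
Proposition~\ref{prop:obs} now shows that $E(a)\se B^{2n}(\mu)$ implies $3\mu\ge x+1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:answer}]
The volume ratio is $7(\frac73)^{n-2}/\mu^n$, which gives the first claim because $\mu>\frac{21}8$. The last claim is the case $x=7$ of Theorem~\ref{thm:C0}.

For the stabilized embedding, fix $R$. Applying \eqref{eq:fold} to a slightly larger ellipsoid, we see that $E(1,7,R)$ embeds with relatively compact image into $B^4(\mu)\times\C$. Hence $E(1,7,R)\se E(\mu,\mu,R')$ for some $R'$. Since $\frac73<\mu$, Lemma~\ref{lem:susp} gives
\[
E\bigl(1,7,(\tfrac73)^{\times(n-2)},R\bigr)\se B^{2n}(\mu)\times\C .
\]
Every compact subset of $E\times\C$ lies in the ellipsoid on the left when $R$ is large.
\end{proof}

\subsection{The cubic surface}

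\begin{proposition}\label{prop:55}
If $E\bigl(5,5,1,(\frac52)^{\times(n-3)}\bigr)\se B^{2n}(\mu)$, then $\mu\ge\frac{10}3$.
\end{proposition}

\begin{proof}
Let $H_1$ be a cubic hypersurface and $H_2,\dots,H_k$ be hyperplanes, meeting transversally in a smooth cubic surface $S\subset\C P^3$. Let $p\in S$ be a general point. The section of $S$ by its tangent plane at $p$ is an irreducible cubic $C$ with a node at $p$.

The vector $a=(5,5,1,(\frac52)^{\times(n-3)})$ has the form in Lemma~\ref{lem:normal}(ii), with $w=5$, $\nu_1=5$ and $\nu_j=2$ for $j\ge2$. So $\mult_aC=10$. The curve $\wh C$ is smooth and rational, with square $3-4=-1$ in $\wh S$. Moreover
\[
\wh H_1\cdot\wh C=9-10=-1,\qquad\wh H_j\cdot\wh C=3-4=-1\quad(j\ge2).
\]
Thus condition (a) holds.

For (b) take $\eta=3H$, so that $\eta\cdot C=9<10$. A curve $\Gamma$ not contained in $H_1$ has $\mult_a\Gamma\le H_1\cdot\Gamma=3\deg\Gamma$. A curve not contained in $H_j$, where $j\ge2$, has $\mult_a\Gamma\le\frac52\deg\Gamma$. Finally, let $\Gamma\ne C$ be an irreducible curve in $S$, of multiplicity $m$ at $p$. Then $2m\le\Gamma\cdot C=\deg\Gamma$, so $\mult_a\Gamma=5m\le\frac52\deg\Gamma$. Proposition~\ref{prop:obs} now gives $3\mu\ge10$.
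\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cubic}]
Let $E$ be the ellipsoid in the statement. It contains $\frac15\min(x,5)$ times the ellipsoid in Proposition~\ref{prop:55}, up to a permutation of the axes. This gives the lower bound $\frac23\min(x,5)$.

Recall that the $n$th Ekeland--Hofer capacity of an ellipsoid is the $n$th smallest positive integer multiple of its axes, counted with repetitions \cite{EH}. For $B^{2n}(\mu)$ it is $\mu$. For $E$ it is at least $3$, since only the multiples $1,2,y_4,\dots,y_n$ can be smaller than $3$. This gives the lower bound $3$.

For the upper bound we use $E(1,4)\se B^4(2)$ from \cite{MS}, together with two of the full fillings in the Pell stairs of Frenkel and M\"uller \cite{FM}, namely
\[
E(1,\tfrac92)\se E(\tfrac32,3),\qquad E(1,\tfrac{50}9)\se E(\tfrac53,\tfrac{10}3).
\]
By Lemma~\ref{lem:susp}, these give
\[
E(1,\tfrac92,6)\se E(\tfrac32,3,6)\se B^6(3),\qquad
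E(1,\tfrac{50}9,\tfrac{20}3)\se E(\tfrac53,\tfrac{10}3,\tfrac{20}3)\se B^6(\tfrac{10}3).
\]
The ellipsoid $E(1,x,y)$ lies in $E(1,\frac92,6)$ when $x\le\frac92$. It lies in $\frac{2x}9E(1,\frac92,6)$ when $\frac92\le x\le5$, and in $E(1,\frac{50}9,\frac{20}3)$ when $5\le x\le\frac{50}9$. This proves the theorem for $n=3$. The general case follows by suspension, because $y_j\le3$.
\end{proof}

\begin{thebibliography}{CGHM}

\bibitem[BH1]{BH1} O. Buse and R. Hind, Symplectic embeddings of ellipsoids in dimension greater than four, {\it Geom. Topol.} {\bf 15} (2011), 2091--2110.

\bibitem[BH2]{BH2} O. Buse and R. Hind, Ellipsoid embeddings and symplectic packing stability, {\it Compos. Math.} {\bf 149} (2013), 889--902.

\bibitem[CLS]{CLS} D. Cox, J. Little and H. Schenck, {\it Toric Varieties}, Grad. Stud. Math. {\bf 124}, Amer. Math. Soc., 2011.

\bibitem[CG]{CG} D. Cristofaro-Gardiner, Symplectic embeddings from concave toric domains into convex ones, {\it J. Differential Geom.} {\bf 112} (2019), 199--232.

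\bibitem[CGH]{CGH} D. Cristofaro-Gardiner and R. Hind, Symplectic embeddings of products, {\it Comment. Math. Helv.} {\bf 93} (2018), 1--32.

\bibitem[CGHM]{CGHM} D. Cristofaro-Gardiner, R. Hind and D. McDuff, The ghost stairs stabilize to sharp symplectic embedding obstructions, {\it J. Topol.} {\bf 11} (2018), 309--378.

\bibitem[CGHS]{CGHS} D. Cristofaro-Gardiner, R. Hind and K. Siegel, Higher symplectic capacities and the stabilized embedding problem for integral ellipsoids, {\it J. Fixed Point Theory Appl.} {\bf 24} (2022).

\bibitem[dF]{dF} T. de Fernex, Negative curves on very general blow-ups of $\mathbb P^2$, in {\it Projective Varieties with Unexpected Properties}, de Gruyter, 2005; arXiv:math/0512631.

\bibitem[EH]{EH} I. Ekeland and H. Hofer, Symplectic topology and Hamiltonian dynamics II, {\it Math. Z.} {\bf 203} (1990), 553--567.

\bibitem[F]{F} S. Faisal, Stabilized symplectic embeddings of higher-dimensional ellipsoids, arXiv:2512.08720.

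\bibitem[FM]{FM} D. Frenkel and D. M\"uller, Symplectic embeddings of 4-dimensional ellipsoids into cubes, {\it J. Symplectic Geom.} {\bf 13} (2015), 765--847.

\bibitem[FO]{FO} K. Fukaya and K. Ono, Arnold conjecture and Gromov--Witten invariant, {\it Topology} {\bf 38} (1999), 933--1048.

\bibitem[G]{G} L. Guth, Symplectic embeddings of polydisks, {\it Invent. Math.} {\bf 172} (2008), 477--489.

\bibitem[Hi]{Hi} R. Hind, Some optimal embeddings of symplectic ellipsoids, {\it J. Topol.} {\bf 8} (2015), 871--883.

\bibitem[HK]{HK} R. Hind and E. Kerman, New obstructions to symplectic embeddings, {\it Invent. Math.} {\bf 196} (2014), 383--452.

\bibitem[Hu]{Hu} M. Hutchings, Quantitative embedded contact homology, {\it J. Differential Geom.} {\bf 88} (2011), 231--266.

\bibitem[La]{La} R. Lazarsfeld, {\it Positivity in Algebraic Geometry I}, Springer, 2004.

\bibitem[LT]{LT} J. Li and G. Tian, Virtual moduli cycles and Gromov--Witten invariants of general symplectic manifolds, in {\it Topics in Symplectic $4$-Manifolds}, International Press, 1998, 47--83.

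\bibitem[M1]{M1} D. McDuff, Symplectic embeddings of $4$-dimensional ellipsoids, {\it J. Topol.} {\bf 2} (2009), 1--22; Corrigendum, {\bf 8} (2015), 1119--1122.

\bibitem[M2]{M2} D. McDuff, The Hofer conjecture on embedding symplectic ellipsoids, {\it J. Differential Geom.} {\bf 88} (2011), 519--532.

\bibitem[MP]{MP} D. McDuff and L. Polterovich, Symplectic packings and algebraic geometry, {\it Invent. Math.} {\bf 115} (1994), 405--429.

\bibitem[MS]{MS} D. McDuff and F. Schlenk, The embedding capacity of 4-dimensional symplectic ellipsoids, {\it Ann. of Math.} (2) {\bf 175} (2012), 1191--1282.

\bibitem[MSi1]{MSi1} D. McDuff and K. Siegel, Ellipsoidal superpotentials and singular curve counts, arXiv:2308.07542.

\bibitem[MSi2]{MSi2} D. McDuff and K. Siegel, Sesquicuspidal curves, scattering diagrams, and symplectic nonsqueezing, arXiv:2412.00561.

\bibitem[N]{N} M. Nagata, On rational surfaces II, {\it Mem. Coll. Sci. Univ. Kyoto Ser. A Math.} {\bf 33} (1960), 271--293.

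\bibitem[OAI]{OAI} OpenAI, Symplectic ball packings in higher dimensions, preprint, September 2026, github.com/openai/math.

\bibitem[S]{S} K. Siegel, Higher symplectic capacities, arXiv:1902.01490.

\bibitem[SY]{SY} K. Siegel and Y. Yao, On symplectic packing problems in higher dimensions, arXiv:2312.13224.

\end{thebibliography}
\end{document}
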